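# Monotone inclusions are well conditioned after a Gaussian tilt: smoothed linear convergence and support identification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guarantees of linear convergence and support identification for first-order methods rest on error bounds and nondegeneracy margins. These are usually assumed, and their constants can be arbitrarily bad. We prove that for every monotone operator, a Gaussian perturbation of size σ of the right-hand side gives, with probability 1−δ, an error bound throughout a prescribed compact convex set K with constant O(w(K)/(σδ)), where w is the Gaussian width. The estimate is dimension-free, and it is optimal up to an absolute factor for every K. We deduce that the inexact proximal-gradient method, with a computable threshold, finds the exact support of a perturbed overlapping group lasso in a number of iterations polynomial in the sparsity and log n, without strong convexity or nondegeneracy. We also deduce that restarted PDHG has polynomial smoothed complexity for linear, second-order cone and semidefinite programming, including identification of the optimal support and ranks.

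## 1. Results

Throughout, |·| is the Euclidean norm, G is a standard Gaussian vector, and δ∈(0,1). The letter C and the symbol O(·) involve only absolute constants. Upper bounds on the probability of a set not known to be measurable refer to outer probability.

### 1.1 The error bound

An operator $T:\mathbb R^n\rightrightarrows\mathbb R^n$ is *monotone* if $\langle u-u',x-x'\rangle\ge0$ whenever $u\in T(x)$ and $u'\in T(x')$. Convex minimization, conic programming and convex–concave games all take the form $v\in T(x)$.

For a nonempty compact convex set $K$, let $\kappa_{T,K}(v)\in[0,\infty]$ be the infimum of all $t\ge 0$ such that
$$|x-x^*|\le t\,|u-v|\qquad\text{whenever } x,x^*\in K,\quad u\in T(x),\quad v\in T(x^*).$$
If $\kappa=\kappa_{T,K}(v)$ is finite, then $K$ contains at most one solution $x^*$, and any such solution satisfies $|x-x^*|\le\kappa\operatorname{dist}(v,T(x))$ on all of $K\cap\operatorname{dom}T$. The Gaussian width of $K$ is $w(K)=\mathbb E\max_{x\in K}\langle G,x\rangle$.

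**Theorem 1.** (a) For every monotone $T$, every $K$, every $\bar v\in\mathbb R^n$ and all $\sigma,t>0$,
$$\Pr\big[\kappa_{T,K}(\bar v+\sigma G)>t\big]\le 1300\,\frac{w(K)}{\sigma t}.$$
(b) For every $K$, with the supremum taken over closed proper convex functions $\varphi$,
$$\sup_\varphi\ \liminf_{t\to\infty}\ t\,\Pr\big[\kappa_{\partial\varphi,K}(\sigma G)>t\big]\ge \frac{2w(K)}{\sigma}.$$

No smoothness, polyhedrality, semialgebraicity or constraint qualification is assumed. A Euclidean ball of radius $R$ has width at most $R\sqrt n$. An $\ell_1$ ball of radius $R$ has width at most $R\sqrt{2\log 2n}$.

### 1.2 Support identification with inexact proximal steps

Let $f\ge0$ be convex on $\mathbb R^n$ with $L$-Lipschitz gradient. Let $r(x)=\sum_g\lambda_g|x_g|$, where the weights are positive and the groups $g\subseteq[n]$ cover $[n]$ and may overlap arbitrarily. Fix $\lambda>0$ with $r\ge\lambda\|\cdot\|_1$, and $R>0$ with $R\ge 2f(0)/\lambda$. Put
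$$\Lambda=\max_i\sum_{g\ni i}\lambda_g,\qquad \beta=\Lambda+LR.$$

We minimize $\Phi=f+r-\langle v,\cdot\rangle$ using the models
$$Q_k(x)=f(x_k)+\langle\nabla f(x_k),x-x_k\rangle+\tfrac L2|x-x_k|^2+r(x)-\langle v,x\rangle .$$
The next iterate may be **any** point satisfying
$$Q_k(x_{k+1})-\min Q_k\le\tfrac12\big(Q_k(x_k)-\min Q_k\big).\tag{1}$$
This is the second adaptive criterion of Dai and Robinson [1], with constant step $1/L$. Define the computable quantities
$$e_k=2\sqrt{\big(\Phi(x_k)-Q_k(x_{k+1})\big)/L},\qquad \widehat S_k=\{i:\ |x_{k,i}|>\sqrt{Re_k}\}.$$

**Theorem 2.** Let $v=\sigma G$ with $0<\sigma\le\lambda/\sqrt{8\log(6n/\delta)}$, and put
$$\Gamma=1+\frac{3900\,LR\sqrt{2\log 2n}}{\sigma\delta}.$$
With probability at least $1-\delta$, the function $\Phi$ has a unique minimizer $x^*$, and every sequence satisfying (1) with $x_0=0$ obeys
$$\Phi(x_k)-\Phi(x^*)\le\tfrac12LR^2e^{-k/(4\Gamma)}.$$
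On the same event, with $s=|\operatorname{supp}x^*|$,
$$\widehat S_k=\operatorname{supp}x^*\qquad\text{for all }k\ge C\,\Gamma\,(s+1)^2\log\frac{n\beta}{\sigma\delta}.$$

The active groups are those meeting $\operatorname{supp}x^*$, so they are identified as well.

### 1.3 Conic programming

Let $\mathcal C\subset\mathbb R^n$ be a product of nonnegative orthants, second-order cones and positive semidefinite cones (with the Frobenius norm). Consider
$$\min\ \langle c,x\rangle\quad\text{subject to}\quad Ax=b,\ x\in\mathcal C,$$
with $A\in\mathbb R^{m\times n}$, and put $N=m+n$.

We use the perturbation model of Spielman and Teng [2]. An adversary picks data with $\|\bar A\|,|\bar b|,|\bar c|\le1$. Independent $\mathcal N(0,\sigma^2)$ noise, with $\sigma\le1$, is then added to every entry. Put
$$M=1+\sigma\big(2\sqrt N+\sqrt{2\log(15/\delta)}\big),\qquad \Xi=\frac{M^3N^2}{(\sigma\delta)^3}.$$

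The *type* of $x\in\mathcal C$ records its zero orthant coordinates, the rank of each semidefinite block, and whether each second-order block is zero, nonzero on the boundary, or interior.

**Theorem 3.** With probability at least $1-\delta$ the following holds. If the perturbed program has a KKT pair $z^*=(x^*,y^*)$, then this pair is unique, and restarted Halpern PDHG started at $0$ (defined in Sections 4 and 6):

- is within distance $\varepsilon\in(0,1)$ of $z^*$ after $O(\Xi\log(\Xi/\varepsilon))$ iterations;
- produces only projected primal points of the same type as $x^*$ after $O(N\Xi\log\Xi)$ iterations.

The algorithm does not need to know $\sigma$ or any condition number.

As in all smoothed analysis, Theorems 2 and 3 concern the perturbed instance. Theorem 2 counts outer iterations, as [1] does. We do not claim that the exponents in these two theorems are optimal.

### 1.4 Best previous results

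**Identification.** Nutini, Schmidt and Hare [3] bound the identification time of exact proximal gradient under strong convexity and nondegeneracy. Dai and Robinson [1] treat inexact steps for overlapping groups. They assume strong convexity, uniform Hölder error bounds, and that every dual solution lies strictly inside the ball of every inactive group.

The last assumption fails whenever two inactive groups overlap. One can move dual mass between them along a shared coordinate, preserving optimality, until one of them reaches the boundary of its ball.

Díaz, Izquierdo Lehmann, Lu and Yang [4] remove strict complementarity for primal–dual methods. They assume an error bound, and their estimates depend on its constant and on a stability radius. In all these works the bounds involve quantities of the unknown solution that can be arbitrarily bad.

**Genericity.** Mignot's differentiability theorem [5] implies that $\kappa$ is finite for almost every $v$. Semialgebraic problems generically have identifiable manifolds [6]. These statements give no rates. The bounded variation of monotone maps [7] and the classical maximal inequality give a tail of order $1/t$, but that argument loses factors exponential in the dimension.

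**Probabilistic complexity.** Anagnostides and Sandholm [8] prove a polynomial smoothed error bound for matrix games. Xiong [9] proves polynomial bounds for restarted PDHG on fully random linear programs with a planted solution, which is an average-case model. For semidefinite programs, Jiang [10] proves local linear convergence of PDHG under strict complementarity or nondegeneracy. Cortild and Cartis [11] obtain smoothed linear rates by adding a random positive definite quadratic, which makes a convex objective strongly convex. Our perturbation adds no curvature. Areces, Duchi and Sommers [12] use random tilts of monotone operators to obtain statistical rates for stationarity.

To our knowledge, Theorem 1 is the first polynomial smoothed error bound for general monotone inclusions. Likewise, Theorem 3 appears to be the first polynomial smoothed bound with logarithmic dependence on $1/\varepsilon$ for PDHG on general linear or semidefinite programs.

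## 2. Standard tools

**(F1)** A nonempty monotone operator with domain in a compact convex set $K$ has a maximal monotone extension with domain in $K$. The inverse of this extension has closed graph, is defined on all of $\mathbb R^n$, and is single-valued almost everywhere ([13, Ch. 21], [7]).

**(F2)** For a locally Lipschitz vector field $V$ such that $V$ and $DV$ grow polynomially, $\mathbb E\langle G,V(G)\rangle=\mathbb E\operatorname{div}V(G)$. For a Lipschitz function $h$, under Gaussian measure, $\operatorname{Var}h\le\mathbb E|\nabla h|^2$ and $\mathbb E|h-\mathbb Eh|\le\sqrt{\pi/2}\,\mathbb E|\nabla h|$. These are the Poincaré and Maurey–Pisier inequalities.

**(F3)** Let $O_sh(v)=\mathbb E\,h(e^{-s}v+\sqrt{1-e^{-2s}}\,G)$ be the Ornstein–Uhlenbeck semigroup. For bounded continuous $h\ge0$, put $h^*=\sup_{\tau>0}\tau^{-1}\int_0^\tau O_sh\,ds$. Hopf's maximal ergodic inequality gives $\Pr[h^*(G)>t]\le\mathbb Eh(G)/t$.

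**(F4)** For a nonempty closed convex set $D\subset\mathbb R^d$, we have $\Pr[\operatorname{dist}(G,\operatorname{bd}D)\le\rho]\le8d^{1/4}\rho$. This is Ball's bound $4d^{1/4}$ on Gaussian perimeter [14], integrated over the inner and outer parallel sets of $D$.

**(F5)** Let $Z\subset\mathbb R^N$ be the zero set of a nonzero polynomial of degree at most $d\ge1$. If $\tau\le\rho/(5Nd)$, the points within distance $\tau$ of $Z$ occupy at most a fraction $44Nd\tau/\rho$ of any ball of radius $\rho$ [15, Theorem 1.1].

**(F6)** Let $U$ be nonexpansive in a Hilbert norm with fixed point $z^*$. The Halpern iterates $z_{j+1}=\frac{j+1}{j+2}Uz_j+\frac1{j+2}z_0$ satisfy $\|z_j-Uz_j\|\le2\|z_0-z^*\|/(j+1)$ [16].

## 3. Proof of Theorem 1

We study the solution map $S=T^{-1}$. We first bound its derivative on average. We then use monotonicity to turn bounds on averages into bounds on all difference quotients. The use of Ornstein–Uhlenbeck maximal functions for Lusin-type estimates comes from Ambrosio, Bruè and Trevisan [17], and the use of (F3) for that purpose from Shaposhnikov [18].

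Write $w=w(K)$, $d_K=\operatorname{diam}K$, and
$$h(v)=\max_{x\in K}\langle v,x\rangle,\qquad b(v)=h(v)+h(-v).$$
A segment of length $\ell$ has width $\ell/\sqrt{2\pi}$, so $d_K\le\sqrt{2\pi}\,w$.

In Lemmas 4 and 5, $S:\mathbb R^n\to K$ is monotone and smooth, with bounded derivatives. Write $DS=\Sigma+W$, where $\Sigma\succeq0$ is symmetric and $W$ is skew. Put
$$\mu=\operatorname{div}S+\|W\|_F/\sqrt2 .$$
The nonzero singular values of $W$ come in pairs. Hence $\|DS\|\le\mu$, and also $0\le\operatorname{div}S\le\mu$.

### 3.1 The derivative is small on average

Monotonicity places no pointwise restriction on $W$. Nevertheless, it controls $W$ in mean square.

**Lemma 4.** Under Gaussian measure, $\mathbb E\operatorname{div}S\le w$ and $\mathbb E\|W\|_F^2\le w^2+d_K^2$. Consequently $\mathbb E\mu\le3w$.

*Proof.* Put $q(v)=\langle v,S(v)\rangle\le h(v)$ and $p=\operatorname{div}S\ge0$. By (F2), $\mathbb Ep=\mathbb Eq\le w$.

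For a vector field $V$ write $\nabla^*V=\langle v,V\rangle-\operatorname{div}V$. By (F2) this is the Gaussian adjoint of the gradient. Since $\partial_j\nabla^*S=S_j+\nabla^*(\partial_jS)$, two integrations by parts give
$$\mathbb E(q-p)^2=\mathbb E\langle S,\nabla\nabla^*S\rangle=\mathbb E|S|^2+\mathbb E\operatorname{tr}\big((DS)^2\big).$$
Because $\Sigma\succeq0$,
$$\operatorname{tr}\big((DS)^2\big)=\|\Sigma\|_F^2-\|W\|_F^2\le p^2-\|W\|_F^2 .$$
Therefore
$$\mathbb E\|W\|_F^2\le\mathbb E\big[2qp-q^2+|S|^2\big].$$
Using $p\ge0$, and then (F2) for the field $hS$, we get
$$\mathbb E\,qp\le\mathbb E\,hp=\mathbb E[hq-\langle\nabla h,S\rangle].$$
Since $2hq-q^2\le h^2$, it follows that
$$\mathbb E\|W\|_F^2\le\mathbb E\big[h^2-|\nabla h|^2\big]+\mathbb E|S-\nabla h|^2 .$$
The first term is at most $w^2$ by the Poincaré inequality. The second is at most $d_K^2$, because $\nabla h\in K$ almost everywhere. Finally, $\mathbb E\mu\le w+w\sqrt{(1+2\pi)/2}\le3w$. ∎

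### 3.2 From averages to pointwise bounds

**Lemma 5.** Let $s>0$ and $a=\sqrt{1-e^{-2s}}$. If $|u-v|\le a/4$, then
$$|S(u)-O_sS(v)|\le a\big(11\,O_s\mu(v)+3b(v)\big).$$

*Proof.* Put $Y=e^{-s}v+aG$, $\bar S=\mathbb ES(Y)=O_sS(v)$ and $\xi=(u-v)/a$. Write $S(u)-\bar S=\Delta\theta$ with $\Delta\ge0$ and $|\theta|=1$.

We test monotonicity against the weight $\psi=1+\sin\langle\theta,G\rangle$. It satisfies
$$0\le\psi\le2,\qquad\mathbb E\psi=1,\qquad\mathbb E\nabla\psi=e^{-1/2}\theta .$$
Monotonicity gives $\mathbb E\,\psi\,\langle S(Y)-S(u),Y-u\rangle\ge0$, where
$$Y-u=aG-a\xi-(1-e^{-s})v .$$
Divide by $a$ and integrate the term containing $G$ by parts. Since $1-e^{-s}\le a^2$ and $|\langle S(Y)-S(u),v\rangle|\le b(v)$, we obtain
$$0\le\mathbb E\langle S(Y)-S(u),\nabla\psi-\psi\xi\rangle+2a\,O_s\mu(v)+a\,b(v).\tag{2}$$

Split $S(Y)-S(u)=(S(Y)-\bar S)-\Delta\theta$. The second part contributes
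$$-\Delta\big(e^{-1/2}-\langle\theta,\xi\rangle\big)\le-\Delta/3$$
to the expectation in (2). The first part has mean zero, so the constant term of $\psi$ drops out. Its contribution is therefore at most
$$\mathbb E|\langle S(Y)-\bar S,\theta\rangle|+\mathbb E|\langle S(Y)-\bar S,\xi\rangle|\le\tfrac54\sqrt{\pi/2}\;a\,O_s\mu(v),$$
by the Maurey–Pisier inequality. Thus $\Delta/3\le3.6\,a\,O_s\mu(v)+a\,b(v)$. ∎

### 3.3 Proof of part (a)

Replacing $T$ by $(T-\bar v)/\sigma$, we may assume $\bar v=0$ and $\sigma=1$. We may also assume $t\ge1300w$.

**Smooth maps.** Let $S$ be as above, and suppose $0<\rho=|u-v|<1/4$. Define $s_0$ by $\sqrt{1-e^{-2s_0}}=4\rho$. By averaging, some $s\in[s_0,2s_0]$ has $O_s\mu(v)\le2\mu^*(v)$. The corresponding $a$ lies in $[4\rho,4\sqrt2\rho]$. Applying Lemma 5 to the points $u$ and $v$ gives
$$|S(u)-S(v)|\le\big(250\,\mu^*(v)+34\,b(v)\big)|u-v| .$$
If instead $\rho\ge1/4$, then $|S(u)-S(v)|\le4d_K\rho\le t\rho$.

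By (F3), Lemma 4 and $\mathbb Eb=2w$,
$$\Pr[250\mu^*>3t/4]+\Pr[34b>t/4]\le(1000+272)\,w/t .$$
Hence the closed set
$$\Omega(S)=\{v:\ |S(u)-S(v)|\le t|u-v|\ \text{ for all }u\}$$
has Gaussian measure at least $1-1300w/t$.

**General operators.** Restrict $T$ to $K$. If the restriction is empty, there is nothing to prove. Otherwise extend it by (F1), and let $S$ be the inverse of the extension. Let $E$ be the full-measure set on which $S$ is single-valued.

Convolve $S$ with smooth probability densities whose supports shrink to $0$. This gives smooth monotone maps $S_j:\mathbb R^n\to K$ with bounded derivatives. Since $S$ is bounded and has closed graph, $S_j\to S$ pointwise on $E$.

The set $\Omega=E\cap\limsup_j\Omega(S_j)$ has measure at least $1-1300w/t$. For $v\in\Omega$ and $u\in E$, passing to a subsequence gives $|S(u)-S(v)|\le t|u-v|$.

Now let $v\in\Omega$, let $u$ be arbitrary, and let $x\in S(u)$. Put $\zeta=x-S(v)$. Choose $u_j=u+\epsilon_j\zeta_j\in E$ with $\epsilon_j\downarrow0$ and $\zeta_j\to\zeta$. Monotonicity gives $\langle S(u_j)-x,\zeta_j\rangle\ge0$, so
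$$|\zeta|^2\le\liminf_j\,\langle S(u_j)-S(v),\zeta_j\rangle\le t|u-v|\,|\zeta| .$$
Thus $\kappa_{T,K}\le t$ on $\Omega$. ∎

### 3.4 Proof of part (b)

Take $\sigma=1$. Let $\varphi$ be the indicator function of a polytope $X\subset K$. For an edge $e=[x,y]$, let $\gamma_e$ be the integral of the Gaussian density over the $(n-1)$-dimensional normal cone of $e$.

Apply the divergence theorem, on the normal cone of each vertex $x$, to the constant vector $x$ times the Gaussian density. Summing over the vertices gives
$$w(X)=\sum_{e=[x,y]}|x-y|\,\gamma_e .$$

Let $u$ range over a compact subset of the relative interior of the normal cone of $e$. Put $v=u+\epsilon(x-y)/|x-y|$. For small $\epsilon\neq0$, one endpoint of $e$ maximizes $\langle v,\cdot\rangle$ over $X$, while both endpoints maximize $\langle u,\cdot\rangle$. Hence $\kappa(v)\ge|x-y|/|\epsilon|$.

For large $t$, the slabs $|\epsilon|<|x-y|/t$ belonging to different edges are disjoint. Exhausting the relative interiors by compact sets gives $\liminf_t t\Pr[\kappa>t]\ge2w(X)$. Finally, let $X$ approximate $K$. ∎

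## 4. From the error bound to algorithms

That error bounds imply linear convergence is classical, following Luo and Tseng [19]. We prove the two versions that we need.

**Lemma 6.** Let $f$ be convex with $L$-Lipschitz gradient, and let $r$ be any closed proper convex function. Suppose that $\Phi(x_0)<\infty$, that $\{\Phi\le\Phi(x_0)\}\subset K$, and that $\kappa_{\nabla f+\partial r,K}(v)\le\kappa$. Put $\Gamma=1+\kappa L$ and $g_k=\Phi(x_k)-\min\Phi$. Then $\Phi$ has a unique minimizer $x^*$, and every sequence satisfying (1) obeys
$$g_k\le g_0e^{-k/(4\Gamma)},\qquad|x_k-x^*|\le\Gamma e_k,\qquad e_k\le2\sqrt{g_k/L}.$$

*Proof.* The minimizer exists by compactness and is unique because $\kappa<\infty$. Let $p_k$ minimize $Q_k$, and put $d_k=|x_k-p_k|$ and $\Delta_k=\Phi(x_k)-Q_k(p_k)$. Strong convexity of $Q_k$ gives $\Delta_k\ge Ld_k^2/2$.

Since $\Phi\le Q_k$, condition (1) gives
$$\Delta_k/2\le\Phi(x_k)-Q_k(x_{k+1})\le g_k-g_{k+1}.$$
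In particular $x_k,p_k\in K$ and $d_k\le e_k\le2\sqrt{g_k/L}$.

The vector $L(x_k-p_k)-\nabla f(x_k)+\nabla f(p_k)$ belongs to $\partial\Phi(p_k)$. Its norm is at most $Ld_k$, because $I-\nabla f/L$ is nonexpansive. The error bound gives $|p_k-x^*|\le\kappa Ld_k$, and hence $|x_k-x^*|\le\Gamma e_k$.

By convexity, $\Phi(p_k)-\Phi(x^*)\le\kappa L^2d_k^2\le2\kappa L\Delta_k$. Also $\Phi(x_k)-\Phi(p_k)\le\Delta_k+Ld_k^2/2\le2\Delta_k$. Thus $g_k\le2\Gamma\Delta_k$, and so $g_{k+1}\le(1-\frac1{4\Gamma})g_k$. ∎

Next let $T$ be maximal monotone and $P\succ0$. Define $U$ by
$$P(z-Uz)\in T(Uz)-v .$$
This map is firmly nonexpansive in the norm $\|z\|_P=\langle z,Pz\rangle^{1/2}$. Its fixed points are the solutions of $v\in T(z)$.

The *restarted Halpern method* (see Lu and Yang [20]) runs the iteration in (F6). It restarts from the current point as soon as the residual $\|z-Uz\|_P$ is at most half its value at the last restart.

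**Lemma 7.** Let $z^*$ be a solution, at $P$-distance $D_0$ from the initial point. Suppose $K$ contains every $z\in\operatorname{dom}T$ with $\|z-z^*\|_P\le D_0$, and $\kappa_{T,K}(v)\le\kappa$. Put $\Gamma=1+\kappa\|P\|$. After $k$ steps in total, the iterate $z$ satisfies
$$\|z-z^*\|_P\le\Gamma D_0\,2^{-\lfloor k/(4\Gamma)\rfloor}.$$

*Proof.* By nonexpansiveness, all iterates after a restart point, and their images under $U$, are at least as close to $z^*$ as that point. So $Uz\in K$ for every iterate $z$. The error bound gives $|Uz-z^*|\le\kappa|P(z-Uz)|$, and therefore
$$\|z-z^*\|_P\le\Gamma\|z-Uz\|_P .$$
By (F6), each restart occurs within $4\Gamma$ steps. The initial residual is at most $D_0$ by firm nonexpansiveness. The $j$th restart point is therefore within $\Gamma D_02^{-j}$ of $z^*$. ∎

Together with Theorem 1, these lemmas give smoothed linear convergence for every convex composite problem and every maximal monotone inclusion. For example, take $P=I$, start at $0$, and let $K$ be the ball of radius $2R$. With probability $1-\delta$, if there is a solution of norm at most $R$, then Lemma 7 holds with $\Gamma=1+O(R\sqrt n/(\sigma\delta))$.

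## 5. Proof of Theorem 2

### Linear convergence

With probability at least $1-\delta/3$ we have $\|v\|_\infty\le\lambda/2$. On this event $\Phi\ge\frac\lambda2\|\cdot\|_1$, so
$$\{\Phi\le\Phi(0)\}\subset K:=\{\|x\|_1\le R\}.$$
By Theorem 1, outside a further event of probability $\delta/3$, Lemma 6 applies with the stated $\Gamma$.

Since $r$ is a norm and $v-\nabla f(x^*)\in\partial r(x^*)$, we have $\langle v-\nabla f(x^*),x^*\rangle=r(x^*)$. Smoothness of $f$ then gives $g_0\le L|x^*|^2/2\le LR^2/2$. This proves the first claim.

### The nonzero coordinates are not too small

The idea is that a large gap between the sizes of the coordinates forces part of $v$ to lie near the boundary of a convex set. For $s\ge1$ put
$$\eta_s=\Big(\frac{\sigma\delta}{48\beta(8n)^s}\Big)^2 .$$
This is less than $1$, since $\sigma\le\lambda\le\Lambda\le\beta$.

Fix disjoint sets $I,J\subset[n]$ with $J\ne\emptyset$ and $|I|+|J|=s$. When $\|v_I\|_\infty\le\lambda/2$, let $p_I$ be the least-norm minimizer of $\Phi$ among vectors supported in $I$. It depends only on $v_I$. Define a seminorm on $\mathbb R^J$ and a compact convex set by
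$$r_{I,J}(y)=\sum_{g:\,g\cap I=\emptyset}\lambda_g|y_{g\cap J}|,\qquad D_{I,J}=\partial r_{I,J}(0).$$
Let $E_{I,J}$ be the event that $\|v_I\|_\infty\le\lambda/2$ and
$$\operatorname{dist}\big(v_J-\nabla_Jf(p_I),\ \operatorname{bd}D_{I,J}\big)\le2\beta\sqrt{s\eta_s}.$$
Conditioning on $v_I$ and applying (F4) gives
$$\Pr[E_{I,J}]\le\frac{16s\beta\sqrt{\eta_s}}{\sigma}=\frac{s\delta}{3(8n)^s}.$$
For each $s$ there are at most $(2n)^s$ pairs $(I,J)$. So the union of all these events has probability at most $\frac\delta3\sum_ss4^{-s}<\delta/3$. From now on assume that none of them occurs.

**Claim.** If $s=|\operatorname{supp}x^*|\ge1$, then every nonzero coordinate of $x^*$ has magnitude at least $\Theta:=R\eta_s^{\,s}$.

Write $\eta=\eta_s$. List the nonzero magnitudes as $a_1\ge\dots\ge a_s$, and put $a_0=R\ge a_1$. If the claim fails, then $a_{j+1}<\eta a_j$ for some $0\le j<s$. Let $I$ index the $j$ largest coordinates, and let $J$ index the other nonzero ones. Then $\|x_J^*\|_1\le s\eta R$. We show that $E_{I,J}$ occurs.

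Let $x'$ be $x^*$ with the coordinates in $J$ set to zero. We have $r(x')\le r(x^*)$ and $\|v-\nabla f(x^*)\|_\infty\le\Lambda$. Hence
$$\Phi(p_I)-\Phi(x^*)\le\Phi(x')-\Phi(x^*)\le\Lambda\|x_J^*\|_1+\tfrac L2|x_J^*|^2\le s\eta R\big(\Lambda+\tfrac12LR\big).$$
On the other hand, optimality of $x^*$ and the standard inequality for smooth convex functions give
$$\Phi(p_I)-\Phi(x^*)\ge f(p_I)-f(x^*)-\langle\nabla f(x^*),p_I-x^*\rangle\ge\frac{|\nabla f(p_I)-\nabla f(x^*)|^2}{2L}.$$
Together these yield
$$|\nabla f(p_I)-\nabla f(x^*)|\le\beta\sqrt{s\eta}.\tag{3}$$

For $i\in J$, every group containing $i$ is active, so
$$v_i-\nabla_if(x^*)=\sum_{g\ni i}\lambda_g\frac{x_i^*}{|x_g^*|}.$$
The groups meeting $I$ contribute at most $\Lambda\eta$ in absolute value. The remaining groups contribute the $i$th coordinate of $y=\nabla r_{I,J}(x_J^*)$.

The vector $y$ maximizes the nonzero functional $\langle x_J^*,\cdot\rangle$ over $D_{I,J}$, so it lies on the boundary of $D_{I,J}$. By (3),
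$$|v_J-\nabla_Jf(p_I)-y|\le\sqrt s\,\Lambda\eta+\beta\sqrt{s\eta}\le2\beta\sqrt{s\eta}.$$
Thus $E_{I,J}$ occurs. This contradiction proves the claim. If $s=0$, put $\Theta=R$.

### Identification

Thresholding at a root of a residual is an idea of Facchinei, Fischer and Kanzow [21]. Put $\tau_k=\sqrt{Re_k}$. Lemma 6 gives $e_k\le\sqrt2Re^{-k/(8\Gamma)}$. For
$$k\ge16\Gamma\log(3\Gamma R/\Theta)$$
we get $\tau_k<\Theta/(2\Gamma)$. Since $\Theta\le R$, it follows that
$$|x_k-x^*|\le\Gamma e_k=\Gamma\tau_k^2/R\le\tau_k<\Theta/2 .$$
So $|x_{k,i}|\le\tau_k$ off the support, and $|x_{k,i}|\ge\Theta-\tau_k>\tau_k$ on it. Finally,
$$\log(3\Gamma R/\Theta)=O\big((s+1)^2\log(n\beta/(\sigma\delta))\big).\qquad∎$$

## 6. Algebraic identification and the proof of Theorem 3

### 6.1 A general margin estimate

Once the linear rate is polynomial, an exponentially small nondegeneracy margin suffices for identification. Such a margin holds very generally.

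**Lemma 8.** Let $T=F+T_0$ on $\mathbb R^N$, where $F$ is $(1/\alpha)$-Lipschitz and $T_0$ is maximal monotone. Let $Z$ be the zero set of a nonzero polynomial of degree at most $d\ge1$. For $\rho>0$ put
$$\tau=\frac{\delta\rho}{44Nd}\Big(1+\frac{2\rho}{\alpha\sigma}\Big)^{-N}.$$
With probability at least $1-\delta$ over $v=\bar v+\sigma G$, the following holds. For every solution $z^*$ of $v\in T(z^*)$, the point $u^*=z^*+\alpha(v-F(z^*))$ satisfies $|u^*|>\rho$ or $\operatorname{dist}(u^*,Z)>\tau$.

*Proof.* Let $\mathcal J=(I+\alpha T_0)^{-1}$. Then $z^*=\mathcal Ju^*$ and $v=\Psi(u^*)$, where
$$\Psi(u)=F(\mathcal Ju)+(u-\mathcal Ju)/\alpha$$
is Robinson's normal map. Both $\mathcal J$ and $I-\mathcal J$ are nonexpansive, so $\Psi$ is $(2/\alpha)$-Lipschitz.

Let $E=\{u:|u|\le\rho,\ \operatorname{dist}(u,Z)\le\tau\}$. By (F5),
$$\Pr[v\in\Psi(E)]\le(2\pi\sigma^2)^{-N/2}\Big(\frac2\alpha\Big)^N(2\rho)^N\,\frac{44Nd\tau}{\rho}\le\delta.\qquad∎$$

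For example, let $r$ be any semialgebraic closed proper convex function, and fix a finite semialgebraic partition of $\mathbb R^n$, such as the partition of matrices by rank. The piece containing $\operatorname{prox}_{r/L}(u)$ is locally constant in $u$ off some such $Z$.

For exact proximal gradient, the argument of the proximal map is within $|x_k-x^*|$ of $u^*$. So on the event of Lemma 8, if $|u^*|\le\rho$ and Lemma 6 applies, $x_{k+1}$ lies in the same piece as $x^*$ for all $k\ge8\Gamma\log(2\Gamma\sqrt{g_0/L}/\tau)$. The degree $d$ enters only through its logarithm.

### 6.2 Perturbed conic programs have small solutions

The next argument follows Renegar's approach through distance to infeasibility [22]. Dunagan, Spielman and Teng [23] used (F4) in this way for linear programs.

**Lemma 9.** In the model of Theorem 3, put $\chi=60MN^{3/4}/(\sigma\delta)$. With probability at least $1-3\delta/5$, we have $\|A\|,|b|,|c|\le M$, and every KKT pair satisfies $|z^*|\le R:=3\chi^2$.

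*Proof.* By standard Gaussian concentration, the norm bounds on the data fail with probability at most $\delta/5$.

There is a unit vector $a$ with $\langle a,x\rangle\ge|x|/\sqrt N$ on $\mathcal C$. To obtain it, concatenate all-ones vectors, $\sqrt2$ times the axes of the second-order cones, and identity matrices, and then normalize. Define the closed convex sets
$$X_1=\{Ax-tb:\ x\in\mathcal C,\ t\ge0,\ \langle a,x\rangle+t=1\},$$
$$X_2=\{(Ax,\langle c,x\rangle+t):\ x\in\mathcal C,\ t\ge0,\ \langle a,x\rangle=1\}.$$

Split each row of the noise in $[A,-b]$ into its component along $(a,1)$ and the independent orthogonal component. This writes $X_1$ as a random convex set translated by an independent $\mathcal N(0,\frac{\sigma^2}2I)$ vector. Splitting the rows of $A$ and $c^\top$ along $a$ does the same for $X_2$, with variance $\sigma^2$.

Put $\epsilon=\sigma\delta/(60N^{1/4})$, so that $\chi=M\sqrt N/\epsilon$. By (F4), outside an event of probability $2\delta/5$, the boundaries of both sets are at distance greater than $\epsilon$ from $0$.

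Let $(x^*,y^*)$ be a KKT pair, with value $p=\langle c,x^*\rangle=\langle b,y^*\rangle$. Dual feasibility says that
$$\langle c,x\rangle\ge\langle y^*,Ax\rangle\qquad\text{for all }x\in\mathcal C.\tag{4}$$

Primal feasibility gives $0\in X_1$, so $X_1$ contains the ball of radius $\epsilon$. If $y^*\ne0$, choose $(x,t)$ as in the definition of $X_1$ with $Ax-tb=\epsilon y^*/|y^*|$. Then $|x|\le\sqrt N$ and $t\le1$, and (4) gives
$$\epsilon|y^*|\le M\sqrt N+\max(-p,0).\tag{5}$$

By (4), the nonzero functional $(u,t)\mapsto t-\langle y^*,u\rangle$ is nonnegative on $X_2$. So $0$ is not an interior point of $X_2$, and hence $\operatorname{dist}(0,X_2)>\epsilon$. If $x^*\neq0$, the point $(b,\max(p,0))/\langle a,x^*\rangle$ belongs to $X_2$. Therefore
$$\epsilon|x^*|/\sqrt N\le M+\max(p,0).\tag{6}$$

If $p\ge0$, then (5) gives $|y^*|\le\chi$, so $p\le M\chi$, and (6) gives $|x^*|\le\chi+\chi^2$. If $p\le0$, then (6) gives $|x^*|\le\chi$, so $-p\le M\chi$, and (5) gives $|y^*|\le\chi+\chi^2$. ∎

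### 6.3 Proof of Theorem 3

The KKT conditions read $v\in T(z)$, where
$$v=(-c,b),\qquad T=F+T_0,\qquad F(x,y)=(-A^\top y,\ Ax),$$
and $T_0$ is the normal cone operator of $\mathcal C\times\mathbb R^m$.

Put $\ell=\max(1,\|A\|)$ and $\alpha=1/(2\ell)$. The PDHG step is
$$x^+=\Pi_{\mathcal C}\big(x-\alpha(c-A^\top y)\big),\qquad y^+=y+\alpha\big(b-A(2x^+-x)\big).$$
As is well known, and follows by substitution, this is the map $U$ of Section 4 for
$$P=\begin{pmatrix}2\ell I&A^\top\\A&2\ell I\end{pmatrix},\qquad\ell I\preceq P\preceq3\ell I.$$
Restarted Halpern PDHG is the restarted Halpern method for this $U$.

**Convergence.** Conditionally on $A$, the operator $T$ is fixed and $v$ is Gaussian with covariance $\sigma^2I$. Let $K$ be the ball of radius $3R$ about $0$, with the deterministic $R$ of Lemma 9. By Theorem 1, outside an event of probability $\delta/5$,
$$\kappa_{T,K}(v)=O\big(R\sqrt N/(\sigma\delta)\big).$$
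On the event of Lemma 9, all KKT pairs lie in $K$, so there is at most one. Moreover, $\|z-z^*\|_P\le\|z^*\|_P$ implies $|z|\le(1+\sqrt3)R\le3R$. Thus Lemma 7 applies with $\Gamma=O(\Xi)$. Since also $R=O(\Xi)$, the first claim follows.

**Identification.** Consider the product of the following polynomials in $u\in\mathbb R^n$:

- the orthant coordinates;
- the determinants of the semidefinite blocks;
- the forms $u_0^2-|\bar u|^2$ of the second-order blocks $(u_0,\bar u)$.

This product is nonzero and has degree at most $n$. The type of $\Pi_{\mathcal C}(u)$ is locally constant off its zero set.

Regard the product as a polynomial on $\mathbb R^N$. Apply Lemma 8 conditionally on $A$, with $\rho=3R$ and failure probability $\delta/5$. On the event of Lemma 9,
$$|u^*|\le\tfrac32R+M\le3R,\qquad\log(1/\tau)\le C N\log\Xi.$$
The first component of $u^*$ is $x^*-\alpha(c-A^\top y^*)$, and it projects to $x^*$. The point projected in a PDHG step from $z$ differs from it by at most $2|z-z^*|$. Hence $x^+$ has the same type as $x^*$ whenever $|z-z^*|\le\tau/2$. By Lemma 7, this holds at every step after the first $O(N\Xi\log\Xi)$.

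The failure probabilities sum to at most $\delta$. ∎
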